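# Perfectly matched layers exist, and are exponentially accurate, in periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a perfectly matched layer (PML) for time-harmonic scattering in a periodic medium, in any dimension and at every frequency outside a discrete set. The coefficients need only be bounded and measurable. No assumption is made on the band structure, so backward waves, nonconvex Fermi surfaces, and band crossings are allowed. The layer is exactly reflectionless, including at corners, uses no auxiliary fields, and couples only cells a bounded distance apart. We prove that the truncation error decreases exponentially with the thickness of the layer. The bound is explicit in the size of the scatterer and in the norm of its cutoff resolvent, and so covers high frequencies and strong trapping. The results hold in a black-box framework that contains photonic and elastic crystals, periodic waveguides, and lattices.

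## 1. Introduction

### 1.1. Context and background

Bérenger's PML [3] reduces a scattering problem to a bounded domain. It is local, it does not reflect, and its error is exponentially small in its thickness. When the medium is homogeneous outside the scatterer, these properties are well understood; see [21, 4] for fixed frequency. Galkowski, Lafontaine, and Spence [12] proved that the error of a radial PML is also exponentially small in the frequency, for general black-box scatterers. Averseng, Galkowski, and Spence [1] treated Cartesian layers.

This theory rests on complex scaling. That method requires the medium to be analytic in the direction of scaling, and it damps waves according to their phase velocity. Both features are obstacles in a periodic medium. Oskooi, Zhang, Avniel, and Johnson [23] showed that in a photonic crystal the usual layer reflects even before discretisation, and acts only as a slowly varying absorber. Waves whose phase and group velocities are opposed are amplified [2, 22].

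The available substitutes are of three kinds.

- Dirichlet-to-Neumann maps were constructed for periodic waveguides in [20], and for absorbing two-dimensional crystals in [11]. These maps are nonlocal.
- The periodic Green's function can be computed by deforming the quasimomentum into the complex domain [13, 25, 9]. This also gives a dense problem.
- Local methods exist for special media, including finite-difference Laplacians [6, 19] and uniform waveguides with backward modes [17].

To our knowledge, no local, reflectionless, exponentially accurate layer has been found for general periodic media. This paper constructs one. We state the result for a scalar equation in §1.2, and in a black-box framework in §1.3.

### 1.2. The main results applied to scattering by a defect in a crystal

Write $\Omega_r=(-r,r)^d$. Let $A_0$ (a real symmetric matrix) and $q_0$ (a real scalar) be measurable and $\mathbb Z^d$-periodic, with $c_0\le A_0,q_0\le c_0^{-1}$ for some $c_0>0$. Let $R\ge2$ be an integer. Let $A,q$ satisfy the same bounds and equal $A_0,q_0$ outside $\Omega_{R-1}$. For $\lambda\in\mathbb R$, consider

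$$-\nabla\cdot(A\nabla u)-\lambda qu=f\quad\text{in }\mathbb R^d.\tag{1.1}$$

The outgoing solution is the local limit, as $\epsilon\downarrow0$, of the $H^1$ solutions with $\lambda+i\epsilon$ in place of $\lambda$. Let $\rho$ be the norm of $f\mapsto u$ on $L^2(\Omega_{4R})$.

The computational domain is $\Omega_{N/2}$ with periodic boundary conditions, that is, the torus $Y_N=(\mathbb R/N\mathbb Z)^d$ with $N$ an integer. Given an integer $m$, choose $L\ge1$ integers $b_1<\dots<b_L$ in $(2R+m,\,N-2R-m]$, at least $m$ apart. We call the hyperplanes $\{x_j=b_l\}$ *sheets*. Packed closely, they form a layer of total thickness about $mL$ in each direction. The PML problem is to find $\tilde u\in H^1(Y_N)$ with

$$\int_{Y_N}\big(A\nabla\tilde u\cdot\nabla\bar w-\lambda q\tilde u\bar w\big)+\mathfrak b(\tilde u,w)=\int_{Y_N}f\bar w\quad\text{for all }w\in H^1(Y_N).\tag{1.2}$$

The sesquilinear form $\mathfrak b$ is given by the construction in §1.3.

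**Theorem 1.1.** *There is a set $\mathcal T\subset\mathbb R$, depending only on $A_0,q_0$ and finite in every bounded interval, such that the following holds. For each $\lambda\notin\mathcal T$ there are $m,M,c,C,C_0>0$, depending only on $A_0,q_0,c_0,\lambda$, with these properties.*

*(i) The form $\mathfrak b$ does not depend on the defect and has norm at most $C$. Moreover, $\mathfrak b(u,w)=0$ if the supports of $u$ and $w$ are more than $M$ apart, if one of them is more than $M$ from the sheets, or if one of them lies in $\Omega_R$.*

*(ii) If $\lambda$ is not an $L^2$ eigenvalue of (1.1), then the outgoing solution exists. Suppose in addition that $N\ge C_0R$ and*

$$\mathfrak e:=C\Big(1+\frac\rho R\Big)\frac NR\,e^{-cL}\le1.\tag{1.3}$$

*Then, for every $f\in L^2$ supported in $\Omega_{R-1}$, problem (1.2) has a unique solution, and*

$$\|u-\tilde u\|_{H^1(\Omega_R)}\le\mathfrak e\,\|u\|_{H^1(\Omega_{3R})}.$$

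To compare with [12], let the scatterer have fixed size, and let the period and wavelength be proportional to $1/k$. After dilation, $R\sim k$, and a layer of width $w$ holds $L\sim wk$ sheets. If $\rho\le e^{\Lambda k}$ and $w$ is large enough, the relative error is at most $C\exp(-k(c'w-\Lambda))$. Thus exponential accuracy in frequency and width persists in periodic media. If $\rho=O(R)$, which is the nontrapping rate, and $N\sim R$, then $O(\log(1/\varepsilon))$ sheets give relative error $\varepsilon$, uniformly in $k$.

### 1.3. The main results for black-box scattering

Let $X$ be a complex Hilbert space, representing the unknowns in one cell. Write $|n|=\max_j|n_j|$, $Q_r=\{n\in\mathbb Z^d:|n|\le r\}$, and $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. A *periodic Hamiltonian* on an open interval $I$ is an operator on $\ell^2(\mathbb Z^d;X)$ of the form

$$(P_0(\lambda)u)_n=\sum_{|\alpha|\le1}(H_\alpha-\lambda B_\alpha)u_{n+\alpha},\qquad H_\alpha,B_\alpha\in\mathcal L(X).$$

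Its symbol is $p(z,\lambda)=H(z)-\lambda B(z)=\sum(H_\alpha-\lambda B_\alpha)z^\alpha$. For $z=e^{i\xi}$ with $\xi\in\mathbb T^d$, we require that

- $H(z)$ and $B(z)$ are self-adjoint,
- $\langle B(z)\phi,\phi\rangle>0$ for $\phi\ne0$, and
- $p(z,\lambda)$ is Fredholm for $\lambda\in I$.

A *black-box perturbation* is $P(\lambda)=P_0(\lambda)+V(\lambda)$, where $V$ is bounded, affine in $\lambda$, and satisfies $V=1_{Q_R}V1_{Q_R}$ for an integer $R\ge1$. Put $Q=Q_{2R}$. We say that *limiting absorption holds at $\lambda$* if

$$\mathcal R=\lim_{\epsilon\downarrow0}1_QP(\lambda+i\epsilon)^{-1}1_Q$$

exists in norm. In this setting we write $\rho=\|\mathcal R\|$. Examples are given in §2.1.

The Bloch waves at $\lambda$ and their group velocities are recorded by

$$\mathcal G_\lambda=\Big\{(\xi,g):\ g=\frac{\langle\nabla_\xi p(e^{i\xi},\lambda)\phi,\phi\rangle}{\langle B(e^{i\xi})\phi,\phi\rangle},\quad0\ne\phi\in\ker p(e^{i\xi},\lambda)\Big\}\subset\mathbb T^d\times\mathbb R^d.$$

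An *escape field* at $\lambda$ is a vector $v=(v_1,\dots,v_d)$ of real trigonometric polynomials such that

$$v_j\text{ depends only on }\xi_1,\dots,\xi_j\text{ and has mean zero in }\xi_j,\tag{1.4}$$

$$v(\xi)\cdot g>0\quad\text{for all }(\xi,g)\in\mathcal G_\lambda.\tag{1.5}$$

**Theorem 1.2.** *The set $\mathcal T$ of $\lambda\in I$ at which there is no escape field is finite in every compact subinterval of $I$.*

Fix $\lambda\in I\setminus\mathcal T$ and an escape field $v$. Fix an integer $m\ge1$ such that $\hat v(\alpha)=0$ for $|\alpha|\ge m$. For a small fixed $\theta>0$, put

$$a_j(z)=2\sum_{\alpha_j<0}\hat v_j(\alpha)z^\alpha,\qquad s_j=1-\theta a_j.$$

By (1.4), $\operatorname{Re}a_j(e^{i\xi})=v_j(\xi)$.

A *profile* is a function $\ell:\mathbb Z\to\mathbb Z$ that vanishes on $[-2R-m,2R+m]$ and has increments $\ell(b)-\ell(b-1)\in\{0,1\}$. The points $b$ with increment $1$ are its *sheets*, and they must be at least $m$ apart. The profile has *slope* $\gamma$ if

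$$D:=\sup_n|\ell(n)-\gamma n|<\infty.$$

The layer replaces the plane waves $z^n$ by

$$e_n(z)=\prod_{j=1}^dz_j^{n_j}s_j(z)^{\ell(n_j)}.\tag{1.6}$$

In the next two theorems, and in §§3–5, constants depend only on $P_0,\lambda,v,\theta$. In particular, they do not depend on $V$, $R$, or $\ell$.

**Theorem 1.3 (Perfect matching).** *There is a unique matrix $\tilde P_0$ over $\mathcal L(X)$, with finitely many nonzero entries in each row, such that*

$$\sum_{n'}(\tilde P_0)_{nn'}\,e_{n'}(z)=e_n(z)\,p(z,\lambda).\tag{1.7}$$

*Its entries are bounded by $C$ and vanish for $|n-n'|>M$. It agrees with $P_0$ in the rows and columns indexed by $Q$, and in each row $n$ for which no $n_j$ or $n_j+1$ is a sheet.*

*If $\ell$ has positive slope and limiting absorption holds at $\lambda$, then $\tilde P=\tilde P_0+V$ is invertible on $\ell^2(\mathbb Z^d;X)$, and*

$$1_Q\tilde P^{-1}1_Q=\mathcal R.$$

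*For finitely supported $f$, the sequence $\tilde P^{-1}f$ decays exponentially.*

To truncate, take a profile with $\ell(n+N)=\ell(n)+L$, where $L\ge1$. Then $\tilde P_0$ acts on $N$-periodic sequences. Adding $V$ gives an operator $\tilde P_N$ on $\ell^2((\mathbb Z/N\mathbb Z)^d;X)$.

**Theorem 1.4 (Exponential accuracy).** *There are $c,C,C_0>0$ such that the following holds. Suppose that limiting absorption holds at $\lambda$, that $N\ge C_0R$, and that (1.3) holds. Then $\tilde P_N$ is invertible and, for $f$ supported in $Q_R$,*

$$\|\tilde P_N^{-1}f-\mathcal Rf\|_{\ell^2(Q)}\le\mathfrak e\,\|\mathcal Rf\|_{\ell^2(Q)}.\tag{1.8}$$

*Furthermore,*

$$\|\tilde P_N^{-1}\|\le C(R+\rho)(N/L)^{2d+2}e^{CD}.\tag{1.9}$$

An incident Bloch wave $u^I$ corresponds to $f=-Vu^I$. For a fixed scatterer, with sheets spaced $m$ apart and $N-mL$ fixed, the right-hand side of (1.9) stays bounded as $L\to\infty$.

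Like complex scaling, the layer also computes resonances.

**Corollary 1.5.** *In the setting of §1.2, fix the defect and build the layer from an escape field at $\lambda_0\notin\mathcal T$. Let $L\to\infty$ with $N-mL$ fixed. There are a disc $U$ centred at $\lambda_0$ and constants $c',C'>0$ such that the cutoff resolvent continues meromorphically to $U$ and, for large $L$:*

- *each pole in $U$ is within $C'e^{-c'L}$ of an eigenvalue of the pencil $\tilde P_N(\lambda)$;*
- *each eigenvalue in $U$ is within $C'e^{-c'L}$ of a pole.*

**Remark 1.6 (Scope).** The layer depends on the band structure at $\lambda$, and we make no claim in the time domain. It need not be dissipative, which is the reason for the factor $e^{CD}$ in (1.9). We close it periodically because a Dirichlet cut through a crystal can carry surface waves. The defect must be bounded, and the computational box must exceed it by the factor $C_0$.

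### 1.4. Ideas and method of proof

A Cartesian PML with scaling function $F$ multiplies $e^{ix\cdot\xi}$ by $\exp(-\sum_j\xi_jF(x_j))$. In (1.6), the amplitude of a Bloch wave is multiplied by approximately $\exp(-\theta\sum_jv_j(\xi)\ell(n_j))$. By (1.5), this factor eventually decays along the group velocity. The exponent plays the role of an escape function in the theory of Helffer and Sjöstrand [18].

The difficulty is to find a *local* equation that these modified waves solve *exactly*. Condition (1.4) provides one. It makes $z_j^ms_j$ a monic polynomial in $z_j$ whose coefficients involve only earlier variables. Division by these polynomials, one variable at a time, expresses $z^\alpha e_n$ through boundedly many neighbouring $e_{n'}$. Crossing a sheet applies a fixed difference operator to the field, much as in the recursions for high-order absorbing boundary conditions [16].

The group velocity itself does not usually satisfy (1.4), so Theorem 1.2 is needed. If no escape field exists, the Hahn–Banach theorem gives an obstructing measure, as in Sullivan's theory of cone structures [24]. A cylindrical decomposition of the Bloch variety excludes such measures at all but isolated frequencies. Without the constraint (1.4), stratifications were used for a similar purpose by Gérard and Nier [13, 14].

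Finally, we invert the PML operator by an integral over complex quasimomenta, following the contour deformation in [13, 9]. The truncation error is a sum over periodic images, and we bound each image by shifting the contour. Images were used for homogeneous Cartesian layers in [5].

### 1.5. Immediate implications for the finite-element method

A finite-element discretisation on a periodic mesh is itself a periodic Hamiltonian, with $\dim X<\infty$. One can therefore discretise first and then add the layer, which is exactly reflectionless for the discrete equation. The number of nonzero entries per row grows by a factor of at most $(2M+1)^d$, and only next to the sheets. For a given degree, finding $v$ is a linear feasibility problem on the computed band structure. We have not optimised the constants or carried out numerical experiments.

For example, for the five-point Laplacian one can take $v_j=\sin\xi_j$, $s_j=1-i\theta/z_j$, and $m=2$, whenever $\lambda\notin\{0,4,8\}$. On each grid line crossing a sheet $b$, the layer makes two substitutions:

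- in the equation at $b-1$, replace $u_b$ by $u_b+i\theta u_{b-1}$;
- in the equation at $b$, replace $u_{b-1}$ by $u_{b-1}-i\theta u_{b-2}$.

### 1.6. Outline of the paper

§2 gives examples of periodic Hamiltonians. §3 constructs the PML operator. §4 estimates its inverse when there is no scatterer. §5 proves Theorems 1.3 and 1.4. §6 proves Theorem 1.1 and Corollary 1.5. §7 proves Theorem 1.2.

## 2. Periodic Hamiltonians

We often omit $\lambda$ from the notation.

**Lemma 2.1.** *If $\xi^{(l)}\in\mathbb T^d$, $\|\phi_l\|=1$, and $p(e^{i\xi^{(l)}})\phi_l\to0$, then $(\xi^{(l)},\phi_l)$ has a convergent subsequence. In particular, $\mathcal G_\lambda$ is compact.*

*Proof.* Pass to a subsequence with $\xi^{(l)}\to\xi$. Then $p(e^{i\xi})\phi_l\to0$. Since $p(e^{i\xi})$ is Fredholm, the distance from $\phi_l$ to its finite-dimensional kernel tends to zero. ∎

### 2.1. Examples

**1. Lattices.** Every finite-range tight-binding model is covered, after enlarging the cell.

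**2. Scalar equations in divergence form.** We identify $H^1(\mathbb R^d)$ with a sequence space. Let $\psi\in C_c^\infty(-\frac12,\frac12)$ equal $1$ near $0$. In one variable, define

$$J_nu(x)=\begin{cases}u(x),&x<n,\\ \psi(x-n)u(2n-x),&x>n.\end{cases}$$

Then $J_nJ_{n'}=J_{\min(n,n')}$. The operators $J_{n+1}-J_n$ are therefore mutually annihilating projections whose locally finite sum is the identity.

Let $\Pi_n$, $n\in\mathbb Z^d$, be their tensor products. These are bounded on $L^2$ and $H^1$. The function $\Pi_nu$ is supported in $n+[0,\frac32]^d$ and depends only on the restriction of $u$ to $n+[-\frac12,1]^d$. With $X=\Pi_0H^1$, the map

$$u\mapsto(u_n),\qquad u_n=(\Pi_nu)(\cdot+n),\tag{2.1}$$

is an isomorphism from $H^1(\mathbb R^d)$ onto $\ell^2(\mathbb Z^d;X)$, with inverse $u=\sum u_n(\cdot-n)$. It also identifies $H^1(Y_N)$ with the $N$-periodic sequences, with constants independent of $N$.

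The forms $\int A_0\nabla u\cdot\nabla\bar w$ and $\int q_0u\bar w$ couple only neighbouring sites, and so define $H_\alpha$ and $B_\alpha$. The map $\phi\mapsto\sum z^n\phi(\cdot-n)$ identifies $X$ with the $z$-quasiperiodic $H^1$ functions, and $p(z,\lambda)$ with the usual Bloch cell problem. On the torus, $p(z,-1)$ is coercive, and each $B_\alpha$ is compact. Thus $P_0$ is a periodic Hamiltonian on $I=\mathbb R$, and (1.1) is a black-box perturbation of it.

**3. Elasticity, electromagnetism, waveguides, and plates.** The same projections act componentwise on elastic displacements. They also act on $\mathbb R^d\times\omega$, for a bounded Lipschitz cross-section $\omega$. The Fredholm property follows from Rellich's theorem and Korn's inequality.

For Maxwell's equations, reflect the field as a one-form. The projections are then bounded on $H(\operatorname{curl})$. The cell problem is Fredholm for $\lambda>0$, by the Helmholtz decomposition.

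**4. Impenetrable obstacles.** With a Dirichlet or Neumann obstacle in $\Omega_{R-1}$, the energy space is the direct sum of $\ell^2(\mathbb Z^d\setminus Q_R;X)$ and a separable Hilbert space. Identifying the latter with $\ell^2(Q_R;X)$ gives a black-box perturbation, with $R+1$ in place of $R$.

We verify limiting absorption for Example 2 in §6. In the other examples it remains a hypothesis on the scatterer.

## 3. The PML operator

Take $\theta$ so small that $\theta e^{dm}$ times the sum of the absolute values of the coefficients of $a_j$ is at most $\frac12$. Then $|s_j-1|\le\frac12$ when $z=e^{i\zeta}$ and $|\operatorname{Im}\zeta|\le1$. The same bound holds when $|z_j|\ge1$ and $|z_1|=\dots=|z_{j-1}|=1$. By (1.4),

$$s_j=\sum_{l=0}^{m-1}\sigma_{j,l}\,z_j^{-l},\qquad\sigma_{j,0}=1,$$

where $\sigma_{j,l}$ is a Laurent polynomial in $z_1,\dots,z_{j-1}$. Let $\mathbf 1_j$ denote the $j$th unit vector.

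**Lemma 3.1.** *For $|\alpha|\le1$, the function $z^\alpha e_n$ is a linear combination of the $e_{n'}$ with $|n'-n|\le M$. The coefficients are constants bounded by $C$.*

*Proof.* It suffices to treat multiplication by $z_j^{\pm1}$, and we use induction on $j$. We have $z_je_n=e_{n+\mathbf 1_j}$ unless $n_j+1$ is a sheet, and $z_j^{-1}e_n=e_{n-\mathbf 1_j}$ unless $n_j$ is a sheet.

The profile is constant on the $m$ sites preceding a sheet. If $n_j+1$ is a sheet, then $e_{n+\mathbf 1_j}=z_js_je_n$, and hence

$$z_je_n=e_{n+\mathbf 1_j}-\sum_{l=1}^{m-1}\sigma_{j,l}\,e_{n-(l-1)\mathbf 1_j}.$$

If $n_j$ is a sheet, then

$$z_j^{-1}e_n=s_je_{n-\mathbf 1_j}=\sum_{l=0}^{m-1}\sigma_{j,l}\,e_{n-(l+1)\mathbf 1_j}.$$

For $j=1$, the $\sigma_{j,l}$ are constants. For $j>1$, they are fixed Laurent polynomials in the earlier variables, so we apply the induction hypothesis a bounded number of times. ∎

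We next find the dual basis. For $n\in\mathbb Z$, let $r(n)\in[1,\infty]$ be the distance from $n$ to the first sheet strictly to its right. Put

$$s_j^{[r]}=\sum_{l<\min(r,m)}\sigma_{j,l}z_j^{-l},\qquad e_n^*=\frac1{e_n}\prod_{j=1}^d\frac{s_j^{[r(n_j)]}}{s_j}.$$

Both $e_n$ and $e_n^*$ are holomorphic for $|\operatorname{Im}\zeta|\le1$, and

$$e_n=z^n,\qquad e_n^*=z^{-n}\qquad\text{for }n\in Q_{2R+1}.\tag{3.1}$$

Write $\oint F=(2\pi)^{-d}\int_{\mathbb T^d}F(e^{i\xi})\,d\xi$.

**Lemma 3.2.** $\oint e_ne_{n'}^*=\delta_{nn'}$.

*Proof.* The integrand is a product of $d$ factors, the $j$th depending only on $z_1,\dots,z_j$. Integrating in the order $z_d,\dots,z_1$ reduces the claim to one variable, so we drop the index $j$. Since $s$ has no zeros in $|z|\ge1$, the integral is the constant term of the Laurent expansion at infinity. Let $r=r(n')$ and $b=n'+r$.

- If $n\le n'$, then $e_ne^*_{n'}=z^{n-n'}(1+O(z^{-1}))$. The constant term is $\delta_{nn'}$.
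- If $n'<n<b$, then $e_ne^*_{n'}=z^{n-n'}s^{[r]}/s=z^{n-n'}(1+O(z^{-r}))$. There is no constant term, because $0<n-n'<r$.
- If $n\ge b$, then $e_ne^*_{n'}=\big(z^{n-b}s^{\ell(n)-\ell(b)}\big)\big(z^rs^{[r]}\big)$. The first factor is a polynomial, because $n-b\ge m(\ell(n)-\ell(b))$. The second is a polynomial vanishing at $0$. ∎

**Proposition 3.3.** *The first paragraph of Theorem 1.3 holds. Moreover,*

$$(\tilde P_0)_{nn'}=\oint e_n\,p\,e^*_{n'},\qquad\sum_ne_n^*\,(\tilde P_0)_{nn'}=p\,e_{n'}^*.\tag{3.2}$$

*Proof.* Lemma 3.1 gives existence and the bounds. Lemma 3.2 gives uniqueness and the first formula in (3.2). If no $n_j$ or $n_j+1$ is a sheet, then $z^\alpha e_n=e_{n+\alpha}$ for $|\alpha|\le1$, so row $n$ is unchanged. If $n'\in Q$, then $z^\alpha e^*_{n'}=e^*_{n'-\alpha}$ by (3.1), so column $n'$ is unchanged.

Let $F$ be the difference of the two sides of the second formula, in which the sum is finite. Then $\oint e_nF=0$ for all $n$. The span of the $e_n$ contains $e_0=1$ and is preserved by each $z_j^{\pm1}$. It therefore contains all Laurent polynomials, and so $F=0$. ∎

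## 4. Elliptic estimates and the free resolvent

### 4.1. Ellipticity at complex quasimomenta

**Lemma 4.1.** *There are $\delta,t_0,C>0$, independent of $\theta$, such that*

$$\|p(e^{i\zeta},\lambda+i\epsilon)^{-1}\|\le\frac C{t+\epsilon}$$

*whenever $t,\epsilon\in[0,t_0]$, $t+\epsilon>0$, and $|\operatorname{Im}\zeta+tv(\operatorname{Re}\zeta)|\le\delta t$.*

*Proof.* Let $\xi=\operatorname{Re}\zeta$ and $\tau=t+\epsilon$. Call the operator to be inverted $p'$. With all terms on the right evaluated at $(\xi,\lambda)$,

$$p'=p-i(t\,v\cdot\nabla_\xi p+\epsilon B)+O(\delta\tau+\tau^2).$$

By Lemma 2.1 and (1.5), there is $c_1>0$ such that every unit vector $\phi$ with $\|p\phi\|\le c_1$ satisfies

$$\langle(v\cdot\nabla_\xi p)\phi,\phi\rangle\ge c_1,\qquad\langle B\phi,\phi\rangle\ge c_1.$$

For such $\phi$ we have $-\operatorname{Im}\langle p'\phi,\phi\rangle\ge c_1\tau/2$, provided $\delta$ and $t_0$ are small. For the other unit vectors, $\|p'\phi\|\ge c_1-C\tau\ge c_1\tau/2$. The same bounds hold for the adjoint of $p'$, and the result follows. ∎

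Define $\beta_j(\zeta)=-\theta^{-1}\log s_j(e^{i\zeta})$. On $|\operatorname{Im}\zeta|\le1$, the function $\beta$ and its derivative are bounded uniformly in $\theta$, and $\beta=a+O(\theta)$. Let $\theta\le t_0$ be small and $0\le t\le\theta$. By the contraction principle, the equation

$$\omega=\zeta+it\beta(\zeta)\tag{4.1}$$

has a holomorphic solution $\zeta=\zeta_t(\omega)$ for $|\operatorname{Im}\omega|\le\frac12$. The difference $\zeta_t(\omega)-\omega$ is periodic and $O(t)$, and the Jacobian $\zeta_t'$ is bounded.

If $|\operatorname{Im}\omega|\le\delta t/2$, then

$$|\operatorname{Im}\zeta_t+tv(\operatorname{Re}\zeta_t)|\le\delta t/2+C\theta t.$$

We now fix $\theta$ so that $C\theta\le\delta/2$. Lemma 4.1 then applies, and in particular, for $t>0$,

$$\|p(e^{i\zeta_t(\omega)},\lambda)^{-1}\|\le C/t\qquad\text{for }|\operatorname{Im}\omega|\le\delta t/2.\tag{4.2}$$

For integrals over the deformed torus we write

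$$\oint_tF=(2\pi)^{-d}\int_{\mathbb T^d}F(e^{i\zeta_t(\omega)})\det\zeta_t'(\omega)\,d\omega.$$

For $0<\epsilon\le t_0$, the symbol $p(\cdot,\lambda+i\epsilon)$ is invertible on all these contours, including the real torus $t=0$. Stokes' theorem lets us deform the Fourier integral for $P_0(\lambda+i\epsilon)^{-1}$ and then let $\epsilon\downarrow0$. The outgoing free resolvent therefore has entries

$$G_{nn'}=\oint_tz^{n-n'}p^{-1},\qquad0<t\le\theta.\tag{4.3}$$

Put $K=1_QG1_Q$.

### 4.2. The untruncated layer

**Proposition 4.2.** *If $\ell$ has slope $\gamma>0$, then $\tilde P_0$ is invertible on $\ell^2$ and on $\ell^\infty$. Its inverse $\tilde G$ satisfies*

$$\|\tilde G_{nn'}\|\le C\gamma^{-1}e^{CD}e^{-c\gamma|n-n'|},\qquad1_Q\tilde G1_Q=K.\tag{4.4}$$

*Proof.* Set $t=\gamma\theta\le\theta$ and

$$\tilde G_{nn'}=\oint_te_n\,p^{-1}e_{n'}^*.$$

By (1.7) and (3.2), both $\tilde P_0\tilde G$ and $\tilde G\tilde P_0$ have entries $\oint_te_ne^*_{n'}$. These equal $\delta_{nn'}$ by Stokes' theorem and Lemma 3.2.

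Equation (4.1) says that $z_js_j^\gamma=e^{i\omega_j}$. Since $|\ell(n_j)-\gamma n_j|\le D$ and $\frac12\le|s_j|\le\frac32$, it follows that

$$|e_ne_{n'}^*|\le Ce^{CD}\,|e^{i(n-n')\cdot\omega}|.$$

Shift the integration to $\operatorname{Im}\omega_j=\frac{\delta t}2\operatorname{sgn}(n_j-n_j')$ and use (4.2). This gives the bound in (4.4), and hence boundedness on $\ell^2$ and $\ell^\infty$. The identity in (4.4) follows from (3.1) and (4.3). ∎

### 4.3. The truncated layer

Let $\ell(n+N)=\ell(n)+L$, so that $\gamma=L/N$ and $t=\theta L/N$. For $\nu\in\mathbb Z^d$,

$$e_{n+N\nu}=e^{iN\nu\cdot\omega}e_n,\qquad e^*_{n+N\nu}=e^{-iN\nu\cdot\omega}e^*_n.\tag{4.5}$$

Thus $\tilde P_0$ and $\tilde G$ commute with translations by $N\mathbb Z^d$. On $N$-periodic sequences, $\tilde P_0$ has the inverse $G_N$ with entries $\sum_\nu\tilde G_{n+N\nu,n'}$. By (4.4) and Schur's test,

$$\|G_N\|\le C(N/L)^{d+1}e^{CD}.\tag{4.6}$$

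Put $K_N=1_QG_N1_Q$ and $\mathcal E=K_N-K$.

**Proposition 4.3.** *If $C_0$ is large enough and $N\ge C_0R$, then $\|\mathcal E\|\le CNe^{-cL}$.*

*Proof.* For $f\in\ell^2(Q;X)$, let $\hat f(\zeta)=\sum f_ne^{-in\cdot\zeta}$. By (4.4), $\mathcal E$ is the sum over the images $\nu\ne0$. By (3.1) and (4.5), for $f,h\in\ell^2(Q;X)$,

$$\langle\mathcal Ef,h\rangle=\sum_{\nu\ne0}(2\pi)^{-d}\int_{\mathbb T^d}e^{iN\nu\cdot\omega}\big\langle p(e^{i\zeta_t})^{-1}\hat f(\zeta_t),\hat h(\overline{\zeta_t})\big\rangle\det\zeta_t'\,d\omega.$$

The integrand is holomorphic in $\omega$. In term $\nu$, shift to $\omega=x+iy$ with $y_j=\frac{\delta t}2\operatorname{sgn}\nu_j$. Then $|e^{iN\nu\cdot\omega}|=e^{-\delta\theta L|\nu|_1/2}$, where $|\nu|_1=\sum|\nu_j|$.

On this contour, $|\zeta_t-x|\le Ct$. Taylor's formula and Parseval's identity give

$$\|\hat f(\zeta_t)\|_{L^2(dx)}\le\sum_{\alpha\in\mathbb N_0^d}\frac{(Ct)^{|\alpha|_1}}{\alpha!}\|\partial^\alpha\hat f\|_{L^2(\mathbb T^d)}\le(2\pi)^{d/2}e^{2dCRt}\|f\|,$$

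and likewise for $h$. Using (4.2), we obtain

$$\|\mathcal E\|\le\frac Cte^{C'Rt}\sum_{\nu\ne0}e^{-\delta\theta L|\nu|_1/2}\le\frac{CN}L\exp\Big(-\theta L\Big(\frac\delta2-\frac{C'R}N\Big)\Big).$$

Take $C_0=4C'/\delta$ and $c=\delta\theta/4$. ∎

## 5. Proof of Theorems 1.3 and 1.4 (the main results in the black-box setting)

Letting $\epsilon\downarrow0$ in the resolvent identities gives $\mathcal R=K-KV\mathcal R=K-\mathcal RVK$. Hence, on $\ell^2(Q;X)$,

$$W:=(1+KV)^{-1}=1-\mathcal RV,\qquad\mathcal R=WK.\tag{5.1}$$

We use repeatedly that $1+ST$ is invertible if and only if $1+TS$ is.

*Proof of Theorem 1.3.* The first paragraph is Proposition 3.3. Next, $\tilde P=\tilde P_0(1+\tilde GV)$ and $1_Q\tilde G1_Q=K$. By (5.1), $\tilde P$ is invertible and $1_Q\tilde P^{-1}1_Q=WK=\mathcal R$. Finally, $\tilde u=\tilde P^{-1}f$ equals $\tilde G(f-V\tilde u)$, which decays exponentially by (4.4). ∎

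*Proof of Theorem 1.4.* Let $Q'=Q_{2R-1}$ and $\chi(n)=\min\{1,(2-|n|/R)_+\}$. Then $\chi$ is supported in $Q'$, and $\chi V=V\chi=V$. The commutator $[P_0,\chi]$ acts on $\ell^2(Q;X)$ and has norm at most $C/R$.

*Step 1: two identities.* Let $\mathcal N=\{w\in\ell^2(Q;X):P_0w=0\text{ on }Q'\}$. Both $K$ and $K_N$ are restrictions of two-sided matrix inverses of operators that agree with $P_0$ in the rows and columns indexed by $Q$. Therefore

$$\operatorname{Ran}\mathcal E\subset\mathcal N,\qquad\mathcal EP_0\chi=0,\qquad KP_0\chi=\chi.$$

The last identity and (5.1) give $\mathcal RP\chi=\chi$. For $w\in\mathcal N$ we have $P\chi w=[P_0,\chi]w+Vw$. Applying $\mathcal R$ yields

$$Ww=(1-\chi)w+\mathcal R[P_0,\chi]w,\qquad\|Ww\|\le C(1+\rho/R)\|w\|.\tag{5.2}$$

Now suppose that $y,f\in\ell^2(Q;X)$ and $Py=f$ on $Q'$. Then $P_0\chi y=[P_0,\chi]y+\chi f-Vy$. Applying $\mathcal E$ yields

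$$\mathcal E(f-Vy)=\mathcal E\big((1-\chi)f-[P_0,\chi]y\big).\tag{5.3}$$

Take the constant $C$ in (1.3) large. By (5.2) and Proposition 4.3, we then have

$$\|W|_{\mathcal N}\|\,\|\mathcal E\|\,\max\big(\|[P_0,\chi]\|,R^{-1}\big)\le\mathfrak e/2\le1/2.\tag{5.4}$$

*Step 2: invertibility.* For $w\in\mathcal N$, the vector $y=Ww$ satisfies $y=w-KVy$, so $Py=0$ on $Q'$. By (5.3) and (5.4),

$$\|\mathcal EVWw\|=\|\mathcal E[P_0,\chi]Ww\|\le\tfrac12\|w\|.$$

The range of $\mathcal EVW$ lies in $\mathcal N$, so its spectral radius is at most $\frac12$. Thus $1+K_NV=(1+KV)(1+W\mathcal EV)$ is invertible, and so is $\tilde P_N=\tilde P_0(1+G_NV)$.

*Step 3: the error.* Let $f$ be supported in $Q$. Put $u=\mathcal Rf$ and $y=1_Q\tilde P_N^{-1}f$. Then $y=K_N(f-Vy)$, so

$$y-u=W\mathcal E(f-Vy).$$

By (5.3) and (5.4), $\|y-u\|\le\frac{\mathfrak e}2\big(\|y\|+R\|(1-\chi)f\|\big)$. Consequently,

$$\|y-u\|\le\mathfrak e\big(\|u\|+R\|(1-\chi)f\|\big).\tag{5.5}$$

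This proves (1.8).

*Step 4: the global bound.* For $f$ supported in $Q$, (5.5) gives $\|y\|\le(2\rho+R)\|f\|$. Since $[\tilde P_0,\chi]=[P_0,\chi]$,

$$(1-\chi)\tilde P_N^{-1}f=G_N\big((1-\chi)f-[P_0,\chi]y\big).$$

Hence $\|\tilde P_N^{-1}1_Q\|\le C(1+\|G_N\|)(R+\rho)$. Finally,

$$\tilde P_N^{-1}=(1-\chi)G_N+\tilde P_N^{-1}1_Q\big(\chi+[P_0,\chi]G_N\big),$$

and (1.9) follows from (4.6). ∎

## 6. Proof of Theorem 1.1 and Corollary 1.5 (scattering by a defect in a crystal)

We use the identification (2.1), and take $\mathcal T$ from Theorem 1.2. Fix $\lambda_0\notin\mathcal T$. Decrease $\theta$, if necessary, so that $p(\cdot,-1)$ is invertible on all the contours of §4.

**Lemma 6.1.** *The cutoff resolvent $1_QP(\lambda)^{-1}1_Q$ continues meromorphically from $\operatorname{Im}\lambda>0$ to a disc $U$ centred at $\lambda_0$. If $\lambda_0$ is not an eigenvalue, then it is not a pole.*

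*Proof.* By a Neumann series, (4.2) holds uniformly for $\theta/(2m)\le t\le\theta$ and $\lambda$ in a small disc $U$. Formula (4.3) therefore continues $K(\lambda)=1_QP_0(\lambda)^{-1}1_Q$ holomorphically to $U$.

Put $F(\lambda)=1+K(\lambda)V(\lambda)$. The operators

$$p(z,\lambda)^{-1}-p(z,-1)^{-1}=(\lambda+1)\,p(z,\lambda)^{-1}B(z)\,p(z,-1)^{-1}$$

and $V(\lambda)-V(-1)$ are compact. Hence $F(\lambda)-F(-1)$ is compact. Both $P$ and $P_0$, and therefore $F$, are invertible at $\lambda=-1$ and for $\operatorname{Im}\lambda>0$. The analytic Fredholm theorem shows that the cutoff resolvent $F^{-1}K$ is meromorphic in $U$.

The operator $-q^{-1}\nabla\cdot A\nabla$ is self-adjoint on $L^2(q\,dx)$. If $\lambda_0$ is not an eigenvalue, the spectral theorem gives $\epsilon P(\lambda_0+i\epsilon)^{-1}\to0$ strongly from $H^{-1}$ to $H^1$. This excludes a pole at $\lambda_0$. ∎

*Proof of Theorem 1.1.* Let $\mathfrak b$ be the form of $\tilde P_0-P_0$ on $N$-periodic sequences. Part (i) follows, after increasing $M$, from Theorem 1.3 and the support properties of $\Pi_n$.

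Lemma 6.1 applies with arbitrarily large $R$, so the outgoing solution exists. By Caccioppoli's inequality, the solution operator maps $L^2(\Omega_{4R})$ to $H^1(\Omega_{4R-1})$ with norm at most $C(1+\rho)$. It equals its transpose, so it maps $H^1(\Omega_{2R+1})^*$ to $L^2(\Omega_{4R})$ with the same bound. A second use of Caccioppoli's inequality gives $\|\mathcal R\|\le C(1+\rho)$.

Finally, for any $w\in H^1_{\rm loc}$,

$$C^{-1}\|w\|_{H^1(\Omega_R)}\le\|(w_n)\|_{\ell^2(Q)}\le C\|w\|_{H^1(\Omega_{3R})}.$$

Part (ii) now follows from (1.8). ∎

*Proof of Corollary 1.5.* Shrink $U$ so that its closure lies in the disc of Lemma 6.1 and its boundary contains no pole. For large $L$ we have $t=\theta L/N\ge\theta/(2m)$. The proofs of Propositions 4.2 and 4.3 then apply uniformly for $\lambda\in\overline U$. Thus $F_N=1+K_NV$ is a holomorphic Fredholm family of index zero with $\|F_N-F\|\le C'e^{-cL/2}$. It fails to be invertible exactly at the eigenvalues of $\tilde P_N(\lambda)$.

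By (5.1), $F^{-1}$ has the same poles as the cutoff resolvent. These are finite in number and of finite order. So $\|F^{-1}(F_N-F)\|<1$ outside the open discs of radius $C'e^{-c'L}$ about the poles, and $F_N$ is invertible there.

The Gohberg–Sigal form of Rouché's theorem ([15]; see also [10, Appendix C]) states that, if this inequality holds on a circle, then $F$ and $F_N$ have the same number of characteristic values inside it, counted with multiplicity. Each disc therefore contains an eigenvalue. ∎

## 7. Existence of escape fields

We now prove Theorem 1.2. Fix a compact interval $J\subset I$, and identify $\mathbb T^d$ with $[0,2\pi)^d$. Write $\xi_0=\lambda$ and $\kappa(\lambda,\xi)=\dim\ker p(e^{i\xi},\lambda)$. Extend each group velocity by the component $g_0=-1$.

**Lemma 7.1.** *Let $(w_0,\dots,w_d)$ be the velocity at $(\lambda,\xi)$ of a $C^1$ curve on which $\kappa$ is constant. Then $\sum_{l=0}^dw_lg_l=0$ whenever $(\xi,g)\in\mathcal G_\lambda$.*

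*Proof.* Near the given point, the spectral projection of $p$ for a small neighbourhood of $0$ is $C^1$ along the curve and has rank $\kappa$. Its range contains the kernel, and so equals it. Every kernel vector therefore extends to a $C^1$ family $\phi$ with $p\phi=0$. Differentiating and using self-adjointness gives $\langle\dot p\phi,\phi\rangle=0$. Dividing by $\langle B\phi,\phi\rangle$ gives the claim. ∎

Near any point, $\kappa$ is the nullity of a finite real-analytic matrix, namely the Schur complement of $p$ relative to its kernel at that point. Covering $J\times[0,2\pi]^d$ by finitely many boxes shows that $\kappa$ is bounded and that its level sets are bounded semianalytic sets.

We use the **$C^1$ cell decomposition theorem** [7, Chapter 7, Theorem 3.2], in the o-minimal structure $\mathbb R_{\rm an}$ (see [8]). Given finitely many bounded semianalytic subsets of $\mathbb R^{d+1}$, it provides finite partitions $\mathcal C_j$ of $\mathbb R^{j+1}$, $0\le j\le d$, into *cells*, with the following properties.

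- The cells of $\mathcal C_0$ are points and open intervals.
- For $j\ge1$, each cell of $\mathcal C_j$ lies over a cell of $\mathcal C_{j-1}$. It is either the *graph* of a $C^1$ function or the open *band* between two such graphs, where $\pm\infty$ are allowed.
- Each of the given sets is a union of cells of $\mathcal C_d$.

Apply this to the level sets of $\kappa$ in $J\times[0,2\pi)^d$, with coordinates ordered $\xi_0,\xi_1,\dots,\xi_d$.

*Proof of Theorem 1.2.* Let $\lambda\in J$ lie in an open interval of $\mathcal C_0$. This excludes finitely many values. Suppose that there is no escape field at $\lambda$. Then $\mathcal G_\lambda\ne\emptyset$.

*Step 1: an obstructing measure.* The functions $(\xi,g)\mapsto v(\xi)\cdot g$, with $v$ satisfying (1.4), form a subspace of $C(\mathcal G_\lambda;\mathbb R)$. This subspace misses the open convex cone of strictly positive functions. By the Hahn–Banach and Riesz theorems, it is annihilated by a probability measure $\mu$ on $\mathcal G_\lambda$. Thus, for $1\le j\le d$,

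$$\int e^{i(\alpha_1\xi_1+\dots+\alpha_j\xi_j)}g_j\,d\mu=0\qquad\text{whenever }\alpha_j\ne0.\tag{7.1}$$

Let $\mathbb E_j$ be conditional expectation with respect to $\mu$, given $\xi_1,\dots,\xi_j$. We prove by downward induction that

$$\mathbb E_jg_j=0,\qquad j=d,d-1,\dots,0.\tag{7.2}$$

For $j=0$, this contradicts $g_0=-1$.

Fix $j$ and assume (7.2) for all larger indices. Let $S_j$ be the set of $\xi$ for which $(\lambda,\xi_1,\dots,\xi_j)$ lies in a graph cell. Membership of $S_j$ depends only on $\xi_1,\dots,\xi_j$. In view of the choice of $\lambda$, we put $S_0=\emptyset$.

*Step 2: graph cells.* Let $j\ge1$, and let $\nu_j$ be the pushforward of the signed measure $g_j\mu$ to $\mathbb T^j$. By (7.1), $\nu_j$ is the product of a signed measure on $\mathbb T^{j-1}$ with Lebesgue measure in $\xi_j$. For fixed $\xi_1,\dots,\xi_{j-1}$, only finitely many values of $\xi_j$ occur in $S_j$. Hence $\nu_j$ vanishes on all Borel subsets of $S_j$, which means that $\mathbb E_jg_j=0$ almost everywhere on $S_j$.

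*Step 3: band cells.* For $\xi\notin S_j$, construct a curve through $(\lambda,\xi)$ as follows. Keep $\xi_0,\dots,\xi_{j-1}$ fixed and move $\xi_j$ at unit speed. For $l=j+1,\dots,d$ in turn, let $\xi_l$ follow the graph if the cell of $\mathcal C_l$ is a graph, and keep $\xi_l$ fixed if that cell is a band.

For short times, this $C^1$ curve stays in one cell of $\mathcal C_d$. Its velocity has $w_j=1$, and $w_l$ is a finite Borel function of $\xi_1,\dots,\xi_l$ only. Set $w=0$ on $S_j$. Lemma 7.1 gives $\sum_{l=j}^dw_lg_l=0$ on $\mathcal G_\lambda$.

We claim that, almost everywhere,

$$\sum_{l=j}^rw_l\,\mathbb E_rg_l=0,\qquad r=d,d-1,\dots,j.\tag{7.3}$$

The case $r=d$ follows by applying $\mathbb E_d$. If (7.3) holds for some $r>j$, its last term vanishes by the induction hypothesis. The remaining $w_l$ depend only on $\xi_1,\dots,\xi_{r-1}$, so applying $\mathbb E_{r-1}$ gives (7.3) for $r-1$. The $w_l$ may be unbounded. At each step we therefore first restrict to the set where those still present are bounded by a constant. This set is determined by the conditioning variables, and we then let the constant tend to infinity.

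For $r=j$, (7.3) says that $\mathbb E_jg_j=0$ almost everywhere outside $S_j$. Together with Step 2, this proves (7.2), and hence the theorem. ∎
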